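\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CC}{\mathcal C}
\newcommand{\ep}{\varepsilon}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title[Symplectic mean curvature flow past singularities]
{The mean curvature flow need not remain symplectic past its singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact K\"ahler-Einstein surface. We show that every embedded
symplectic surface in $M$ is symplectically isotopic to one whose mean curvature
flow becomes singular and has no symplectic continuation, even as a Brakke flow of
integral cycles. Every continuation acquires anti-holomorphic tangent planes. In
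$\C P^2$ the initial K\"ahler angle can be arbitrarily small. In the same way, an
almost calibrated Lagrangian flow may have no Lagrangian continuation.
\end{abstract}

\maketitle

\section{Introduction}

A conjecture of Tian [T] predicts that a closed embedded symplectic surface in a
compact K\"ahler-Einstein surface can be isotoped to a symplectic minimal one.
Pseudo-holomorphic curves give one way to attack it ([Sh], [ST]). A second way,
developed in [CT], [CL], [Wa] and [HL1], is to let the surface move by its mean
curvature. This paper is about the second way.

Let $(M,g,\omega)$ be a compact K\"ahler-Einstein surface. The K\"ahler angle
$\alpha$ of an oriented immersed surface $\Sigma$ is given by
$\omega|_\Sigma=\cos\alpha\,d\mu$. The surface is symplectic when $\cos\alpha>0$
and Lagrangian when $\cos\alpha\equiv0$. At a point where $\cos\alpha=-1$ the
tangent plane is a complex line with the reversed orientation, and we call the
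point anti-holomorphic. The flow approach rests on the following equation.

\begin{proposition}([CT], [CL], [Wa])
If $Ric=\Lambda g$, then along a smooth mean curvature flow
\begin{equation}\label{angle}
(\partial_t-\Delta)\cos\alpha=|\overline\nabla J_{\Sigma_t}|^2\cos\alpha
+\Lambda\sin^2\alpha\cos\alpha .
\end{equation}
Here $J_{\Sigma_t}$ rotates the tangent and normal planes by a right angle, and
$|\overline\nabla J_{\Sigma_t}|^2\ge\frac12|H|^2$.
\end{proposition}

So a symplectic surface stays symplectic while the flow is smooth. It has no Type I
singularity ([CL], [Wa]). For $\Lambda>0$, Han and Li [HL1] obtained global
existence and convergence to a holomorphic curve when
$\int\sin^2\alpha/\cos\alpha$ is small compared with a regularity scale of the
initial surface. They later conjectured this for all symplectic initial surfaces
[HL3]. For any $\Lambda$, they conjectured that the symplectic flow is singular only
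at finitely many points at each of a discrete set of times [HL2].

Singularities do occur. Neves [N] found them in the Lagrangian flow.
Sz\'ekelyhidi [Sz] recently constructed neck pinches for almost calibrated
Lagrangians in a compact Calabi-Yau surface, and these are symplectic after a
hyperk\"ahler rotation. His flows can be continued within the same class. The question
which matters for the program is whether this is always possible, at least weakly.

We use a wide notion of solution. A {\it weak flow} is an integral Brakke flow
$\mu_t$ together with a weakly continuous family of integral $2$-cycles $T_t$ such
that, for almost every $t$, the measure $\mu_t-\|T_t\|$ is nonnegative and has even
multiplicity. It {\it starts from} an oriented immersed surface if the initial
measure and the initial cycle are those of the surface. The cycles give the
orientation and prevent the flow from simply vanishing. No bound on the genus or on
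the singular set is imposed. Elliptic regularization produces a global weak flow
from any integral cycle ([I], [W3]).

We shall prove that {\it every embedded symplectic surface in $M$ is symplectically
isotopic to an embedded surface $\Sigma_0$ whose flow becomes singular in finite
time, and all of whose weak continuations have anti-holomorphic points during an
interval of time. In $\C P^2$ there are such $\Sigma_0$ of degree two with
arbitrarily small K\"ahler angle.} In fact the conclusion holds for every weak flow
which starts from a certain smooth time slice $\Sigma_{t_0}$. Thus every compact
K\"ahler-Einstein surface containing an embedded symplectic surface contains a
smooth immersed one from which no global symplectic weak flow starts. The precise
statement is Theorem \ref{main}.

The same construction gives embedded almost calibrated Lagrangians whose flow has no
Lagrangian continuation. Joyce [J] predicted terminal singularities of this kind for
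immersed Lagrangians with obstructed Floer homology. The closest theorem known to us
is due to Cooper and Wolfson [CW] (see also [Li]). They observed that the Brakke flow
of a singular area minimizer among Lagrangians must leave the Lagrangian class. Their
initial surface has cone points of nonzero Maslov index, so it is neither smooth nor
almost calibrated.

The key fact is that the two-valued function
$$u_*=r\Big(\frac54e^{-i\theta/2}+\frac34e^{-3i\theta/2}\Big)$$
winds in the negative direction and satisfies
$$\int_{\R^2}\Big(|Du_*|^2-\frac{|u_*|^2}{2t}\Big)
\frac{e^{-|x-a|^2/4t}}{4\pi t}\,dx\le-\frac1{25}$$
for all $a\in\R^2$ and $t>0$. The graph of $\ep u_*$ is a symplectic and Lagrangian
cone near a double plane, and the inequality keeps Gaussian densities below two. A
weak flow starting near this cone is therefore smooth and embedded at almost every
slightly later time, whatever its singularities were before. But an embedded surface
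bounded by a negative half twist has an anti-holomorphic point. To reach the cone from
an embedded surface, we cancel a pair of double points along a thin valley which the
flow fills in almost at once.

Playing a density bound against a topological obstruction is an idea of Neves [N],
also used in [Sz]. That density below two forces embeddedness is familiar from [EWW].
The count of anti-holomorphic points is a relative form of Webster's formula [We], and
the valley is Morse's cancellation, in a form close to [La].

Our result does not contradict Tian's conjecture. It shows that the conjecture cannot
be reached by following the flow to its singularities and continuing it
symplectically. We do not decide whether some other weak flow from the embedded
surface $\Sigma_0$, which leaves the smooth solution before $t_0$ by opening a neck at
a double point as proposed in [J], can stay symplectic.

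\section{The main result and its proof}

We begin in $\R^4=\C^2$, with $\zeta=x_1+ix_2$, $w=y_1-iy_2$, $r=|\zeta|$ and the
projection $\pi(\zeta,w)=\zeta$. We identify $\zeta$ with $x\in\R^2$. The forms
$$\omega_0=dx_1\wedge dx_2-dy_1\wedge dy_2,\qquad
\sigma_0=dx_1\wedge dy_1+dx_2\wedge dy_2$$
are self-dual and orthogonal, and $\omega_0$ is the K\"ahler form for $(\zeta,w)$. In
$\R^4$, ``symplectic'' refers to $\omega_0$ and ``Lagrangian'' to $\sigma_0$.

Let $\CC$ be the double cover $\zeta=z^2$, where $z=r^{1/2}e^{i\theta/2}$ and
$\theta\in\R/4\pi\mathbb Z$. On $\CC$ the symbols $D$, $\Delta$, $dx$ refer to the
metric $|d\zeta|^2$. For $u:\CC\to\C$ put $\gr(u)=\{(z^2,u(z))\}$, oriented by $z$.
This is an embedded plane if $u$ is odd, has no zero for $z\ne0$, and is a nonzero
multiple of $z$ near $0$. It is Lagrangian if $u=2\partial_\zeta\psi$ with $\psi$ real.
Note that
$$u_*=2\partial_\zeta\big(r^2\cos\tfrac\theta2\big),\qquad |u_*|\ge r/2 .$$
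With $G_t(x)=(4\pi t)^{-1}e^{-|x|^2/4t}$, we define for odd $u$
$$Q(u;a,t)=\int_{\R^2}\Big(|Du|^2-\frac{|u|^2}{2t}\Big)G_t(x-a)\,dx .$$

\begin{proposition}\label{gauss}
$Q(u_*;a,t)\le-1/25$ for all $a\in\R^2$ and $t>0$.
\end{proposition}
{\it Proof:} By scaling we take $t=1/2$. Then integration against $G_t(x-a)$ is the
expectation $\mathbb E$ for a standard Gaussian centered at $a$. We have
$$|u_*|^2=r^2\Big(\frac{17}8+\frac{15}8\cos\theta\Big),\qquad
|Du_*|^2=\frac{121}{32}+\frac{105}{32}\cos\theta .$$
By continuity assume $m=|a|>0$, and write $e(m)=\mathbb E\,r$. Integration by parts gives
$$\mathbb E\cos\theta=\frac{a_1}me',\qquad
\mathbb E(r^2\cos\theta)=a_1e+\frac{a_1}me',\qquad \mathbb E\,r^2=2+m^2.$$
Hence
$$\frac{32}{15}Q=-1-\frac{68}{15}m^2-\frac{a_1}m(4me-3e'),$$
and it is enough to prove
\begin{equation}\label{elem}
0\le 4me-3e'\le0.9+4.5m^2 .
\end{equation}
From $|x|=\frac14\int_0^{2\pi}|x_1\cos\beta+x_2\sin\beta|\,d\beta$ we get
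$e(0)=e_0:=\sqrt{\pi/2}$, $e'(0)=0$ and
$$e''(m)=\frac{e_0}{2\pi}\int_0^{2\pi}\cos^2\beta\,
\exp\big(-\tfrac12m^2\cos^2\beta\big)\,d\beta>0 .$$
So $e_0(\frac12-\frac3{16}m^2)\le e''\le\frac12e_0$. This gives the lower bound in
(\ref{elem}), and also
$$4me-3e'\le e_0\Big(\frac52m+\frac{19}{16}m^3\Big)\le3.15m+1.5m^3 .$$
For $m\le1$ we conclude by $m^3\le m^2$ and $3.15m\le0.9+3m^2$. For $1\le m\le2$ we
conclude by $m^3\le3m^2-2m$. For $m\ge2$ we use $e\le\sqrt{m^2+2}\le m+1/m$ and
$e'(m)\ge e'(2)\ge e_0/2>0.6$. They give $4me-3e'\le4m^2+2.2\le0.9+4.5m^2$.
\hfill Q.E.D.

\medskip

Next comes the topological obstruction. A compact connected oriented embedded surface
$S\subset\{r\le R\}$ will be called {\it negative} if
\begin{itemize}
\item $\partial S=S\cap\{r=R\}$ is a curve $(Re^{i\theta},\gamma(\theta))$,
$\theta\in\R/4\pi\mathbb Z$, and $\gamma(\theta)-\gamma(\theta+2\pi)$ has winding number
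$-1$;
\item along $\partial S$ the tangent planes are positively oriented graphs of slope
less than $1/10$ over the $\zeta$-plane.
\end{itemize}

\begin{proposition}\label{top}
Let $S$ be negative. Let $(g,\omega)$ be a K\"ahler structure near $S$ such that $g$ is
$C^0$-close to the Euclidean metric and $\omega$ is $C^0$-close to $\omega_0$ or to
$\sigma_0$. Then $S$ has an anti-holomorphic point. The required closeness is
independent of $S$.
\end{proposition}
{\it Proof:} Let $\nu:S\to S^2$ be the self-dual part of the Euclidean Gauss map, so that
$\nu^*TS^2\cong TS\otimes_\C NS$ up to the choice of orientation of $S^2$. Along
$\partial S$ the tangent planes lie in a contractible neighborhood of the $\zeta$-plane.
This trivializes all three bundles there, and $\nu(\partial S)$ lies in a small cap
about $\omega_0$. The degree of $\nu$ outside the cap and the relative Euler numbers
satisfy
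$$\pm2\deg\nu=e(TS)+e(NS).$$
The tangent of $\partial S$ turns twice, so $e(TS)=\chi(S)-2$.

Since $S$ is embedded, $e(NS)$ is the linking number of $\partial S$ with its translate by
a small vector $(0,\eta)$. We can deform the even part of $\gamma$ to zero, and the odd
part to $\bar z$ through nowhere vanishing odd maps. So the linking number is the
intersection number of the disc $\{(z^2,\bar z)\}$ with its translate. These meet once.
Both are holomorphic in the coordinates $(\zeta,\bar w)$, which reverse the orientation
of $\R^4$. Thus $e(NS)=-1$, and $\pm2\deg\nu=\chi(S)-3\neq0$.

The Gauss map therefore has nonzero intersection number with each of the sections
$-\omega_0$ and $-\sigma_0$ of the sphere bundle of $\Lambda^+$. It is far from both on
$\partial S$, so this number is unchanged when the metric and the section are perturbed.
An intersection with $-\omega$ is an anti-holomorphic point. \hfill Q.E.D.

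\medskip

We now join the cone to holomorphic parabolas near $0$ and near infinity. Let
$0<\rho<1/4$. Choose smooth functions $b:(0,\infty)\to[0,1]$ and
$p:(0,\infty)\to(0,\infty)$ such that
\begin{itemize}
\item $b=1$ on $[\rho/2,5]$, and $b=0$ outside $(\rho/3,6)$;
\item $p=r^2$ on $[\rho,4]$, and $p/r^{3/2}$ is constant on $(0,\rho/4]$ and on
$[7,\infty)$;
\item $p'>0$ and $p'\ge10|b'|p$.
\end{itemize}
This is possible if the first constant is small and the second is large. We arrange
that $b$ and $p/\rho^2$ are fixed functions of $r/\rho$ for $r\le\rho$, and that $b$ and
$p$ do not depend on $\rho$ for $r\ge4$. Put
$$\psi=p\Big(b\cos\frac\theta2-(1-b)\cos\frac{3\theta}2\Big),\qquad
u=2\partial_\zeta\psi .$$
Then $u=u_*$ for $\rho\le r\le4$, $u=-c_0z$ for $r\le\rho/4$, and $u=-c_\infty z$ for
$r\ge7$, where $c_0,c_\infty>0$. With $C$ independent of $\rho$,
\begin{equation}\label{ubound}
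|u|\le C(1+r),\qquad \sup_{r\le\rho}|u|\le C\rho,\qquad
\int_{r\le\rho}|Du|^2dx\le C\rho^2 .
\end{equation}
The critical points of $\psi$ with $r>0$ give double points of $\gr(u)$. We remove them
by a change of $\psi$ which is small in $L^1$. In the next two propositions constants may
depend on $\rho$ unless we say otherwise.

\begin{proposition}\label{valley}
There is an annulus $\mathcal A=\{\rho/4\le r\le r_1\}\subset\CC$, $r_1\ge7$, such that for
all small $\delta>0$ there is an odd real function $\varphi$, smooth for $r>0$ and equal to
$\psi$ outside $\mathcal A$, with
$$\|\varphi-\psi\|_{L^1}\le C\delta,\qquad |D^j\varphi|\le C_j\delta^{-j},\qquad
|D\varphi|\ge\delta/C\quad\text{on }\mathcal A .$$
\end{proposition}
{\it Proof:} With $q=\sin^2\frac\theta2$ we have
\begin{eqnarray*}
\psi_\theta&=&\tfrac12p\sin\tfrac\theta2\,\big[3(1-b)(3-4q)-b\big],\\
\psi_r&=&\cos\tfrac\theta2\,\big[p'\big(b-(1-b)(1-4q)\big)+pb'(2-4q)\big].
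\end{eqnarray*}
If the first bracket vanishes, then $q\le3/4$ and
$b-(1-b)(1-4q)=\frac23b+2(1-b)\ge\frac23$. The second bracket is then at least
$\frac23p'-2p|b'|>0$. So all critical points lie on the rays $\theta=0$ and
$\theta=2\pi$. By oddness it suffices to treat the first ray.

Let $k(r)=\psi(r,0)=p(2b-1)$. We have $\psi_{\theta\theta}(r,0)=p(9-10b)/4$. This is
positive except on the compact set $\{b\ge9/10\}$, where $k'\ge\frac45p'-2p|b'|>0$. So
there is $\kappa\in C_c^\infty(\rho/4,7)$ with $\psi_{\theta\theta}+2\kappa k'>0$ on the
whole ray. Use the coordinates $(s,\theta)$ given by $r=s+\kappa(s)\theta^2$ near the ray.
In them $\psi$ is even in $\theta$, and
$$\theta\,\partial_\theta\psi\ge c\,\theta^2$$
for small $\theta$ and for $s$ in any fixed compact interval of $(0,\infty)$.

We have $k'<0$ outside $(\rho/3,6)$, and $k'\to-\infty$ at infinity. Hence there is
$h\in C_c^\infty(\rho/4,\infty)$ with $h\ge0$ and $h'>k'$ everywhere: let $h$ rise steeply
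on $[\rho/3,6]$ and then descend slowly. Take $r_1\geq 7$ beyond its support. Let $\beta$ be
an even cut off function supported in $[-1,1]$, equal to $1$ on $[-\frac12,\frac12]$ and
nonincreasing on $[0,1]$. Put
$$\varphi=\psi-h(s)\beta(\theta/\delta)$$
near $\theta=0$, and make the odd modification near $\theta=2\pi$. Near the first ray, within
$\mathcal A$, we still have $\theta\,\partial_\theta\varphi\ge c\theta^2$. For
$|\theta|\le\delta/2$ we also have $\partial_s\varphi=k'-h'+O(\delta^2)\le-c$. This gives the
lower bound for $|D\varphi|$. The other two bounds follow from the formula for $\varphi$.
\hfill Q.E.D.

\medskip

For small $\ep>0$ we set
$$\delta=\ep^{1/10},\qquad t_\ep=\delta^{1/4},\qquad u_\delta=2\partial_\zeta\varphi,\qquad
P_\ep=\gr(\ep u_\delta).$$
The surface $P_\ep$ is a properly embedded Lagrangian plane. It is holomorphic outside
$\mathcal A$ and has slope at most $C\ep\delta^{-2}$ over $\mathcal A$. So its K\"ahler angle
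tends to zero uniformly with $\ep$. Let $K-1$ be the supremum of the norm $|A|$ of the second
fundamental form over $P_\ep$ and over the parabola $\gr(-\ep c_\infty z)$. Then
$K\le C\ep^{-2}$. The next estimate says that the valley has disappeared at time $t_\ep$.

\begin{proposition}\label{short}
Fix $\rho$ and let $\ep$ be small. Let $F:\CC\times[0,t']\to\R^4$, $t'\le t_\ep$, be a smooth
mean curvature flow from $P_\ep$ with $|A|\le2K$. Then $|A|\le K$.

If $t'=t_\ep$, then $|w|\le C\ep(1+r)$ on the final surface, with $C$ independent of $\rho$.
Its area measure $\mu$ satisfies
\begin{equation}\label{initial}
\int f\,d\mu\le\int_\CC f(x,\ep v)\Big(1+\frac{\ep^2}2|Dv|^2\Big)dx+\ep^3
\end{equation}
for all smooth $f\ge0$ with $f+|Df|\le\ep^{-2}$ on $B_{1/2}(0)$. Here $v:\CC\to\C$ equals $u$
near $0$, and $\sup(|v-u|+|Dv-Du|)\to0$ as $\ep\to0$, uniformly in $F$.
\end{proposition}
{\it Proof:} We write $O(\ep^\infty)$ for a quantity which is $O(\ep^j)$ for every $j$. The
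flow is complete with bounded curvature, so the maximum principle applies [EH]. The usual
derivative estimates and the bounds for $P_\ep$ give $|\nabla^jA|\le C_j\ep^{-2j-2}$.

We first show that the center hardly moves. By (\ref{angle}), $\cos\alpha$ stays positive,
and $1-\cos\alpha$ is a subsolution of the heat equation. It vanishes initially for
$r\le\rho/4$. For $N=t_\ep^{-1/2}$ the function
$$\sum_{i=1,2}\sum_\pm\exp\big(N(\pm x_i-\rho/6)+N^2t\big)$$
is a supersolution, and it is at least $1$ for $r\ge\rho/4$. Hence
$1-\cos\alpha=O(\ep^\infty)$ for $r\le\rho/8$. So $J_{\Sigma_t}$ is within $O(\ep^\infty)$ of
a constant there. We interpolate with the bounds for $\nabla^jA$ on intrinsic balls of radius
$\ep^3$, and use $|H|^2\le2|\overline\nabla J_{\Sigma_t}|^2$. This gives
$\nabla^jH=O(\ep^\infty)$ for $r\le\rho/9$. Therefore
\begin{equation}\label{static}
F(\cdot,t)-F(\cdot,0)=O(\ep^\infty)\quad\text{in every $C^j$ on }\{r\le\rho/10\}\subset\CC .
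\end{equation}

Next consider $\Omega=\{r\ge\rho/40\}\subset\CC$. Let $\xi$ be the unit tangent $2$-vector and
$\xi_0$ that of the $\zeta$-plane. On the parabolic boundary of $\Omega\times[0,t']$ we have
$$|A|\le C\ep\delta^{-3},\qquad|\xi-\xi_0|\le C\ep\delta^{-2}.$$
Since $(\partial_t-\Delta)|A|^2\le C|A|^4$ and $|(\partial_t-\Delta)\xi|\le C|A|^2$, these
bounds hold on all of $\Omega\times[0,t']$ with a larger $C$. Together with (\ref{static})
this proves $|A|\le K$.

It also shows that $\pi\circ F(\cdot,t)$ lifts to a proper local diffeomorphism
$\Omega\to\CC$. The lift is uniformly close to the identity, and $C^1$-close to it near
$\partial\Omega$. It has degree one, so it is injective. Over $r\ge\rho/30$ the flow is thus
the graph of a function $U$ on $\CC$, and
$$U_t=g^{ij}U_{ij},\qquad|DU|\le C\ep\delta^{-2},\qquad|D^2U|\le C\ep\delta^{-3}.$$
Let $q$ be $U/\ep-u$ multiplied by a cut off function which vanishes for $r\le\rho/25$ and
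equals $1$ for $r\ge\rho/20$. By (\ref{static}) the cut off causes errors $O(\ep^\infty)$.
Since $\Delta u$ is bounded and $\ep^2\delta^{-7}\to0$, we get
$$|q_t-\Delta q|\le C,\qquad|q|+|Dq|\le C\delta^{-3},\qquad
q(\cdot,0)=2\partial_\zeta(\varphi-\psi).$$
Multiply $q$ by a cut off function on a flat disc of radius $\rho/100$, equal to $1$ on the
half disc. Apply Duhamel's formula in the plane at the center of the disc, and move the
derivative in the initial term onto the kernel. At time $t_\ep$ we find
$$|q|+|Dq|\le C\big(t_\ep^{-2}\|\varphi-\psi\|_{L^1}+t_\ep^{1/2}
+\delta^{-3}e^{-c/t_\ep}\big)\longrightarrow0 .$$

Put $v=u+q(\cdot,t_\ep)$. The final surface equals $\gr(\ep v)$ over $r\ge\rho/20$. Over
$r\le\rho/20$ both surfaces are $O(\ep^\infty)$-close in $C^1$ to the parabola
$\gr(-\ep c_0z)$. The area element of $\gr(\ep v)$ is
$$\big(1+\ep^2|Dv|^2+\ep^4(\det Dv)^2\big)^{1/2}\le1+\tfrac12\ep^2|Dv|^2 .$$
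This proves (\ref{initial}). The height bound follows from (\ref{ubound}). \hfill Q.E.D.

\medskip

We recall what is needed about integral Brakke flows of surfaces. A point of the space-time
support is {\it regular} if the flow is smooth, embedded and of multiplicity one in a full
space-time neighborhood of it. The flow is {\it unit regular} if every point of Gaussian
density one is regular. It is {\it cyclic} if almost every time slice has no boundary mod $2$.
Huisken's monotonicity formula [H], with or without a weight, holds for Brakke flows.

\begin{theorem}\label{known}
The following hold in $\R^4$. In (a) and (b) the flows of the sequence may be taken in metrics
which converge smoothly to the Euclidean one on compact sets.

(a) ([I], [W2], [W3], [SW]) A sequence of integral Brakke flows with locally bounded initial
masses has a subsequence converging to an integral Brakke flow. After the initial time, limits
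of points of the supports lie in the support of the limit. Limits of cyclic flows are cyclic,
and limits of unit regular flows are unit regular. The same holds in an open subset, given
local mass bounds there.

(b) ([B], [KT], [To]) Near a regular point of the limit the convergence is smooth.

(c) ([W1]) Outside a set of parabolic Hausdorff dimension at most one, every point of the
support has a tangent flow which is a stationary cone for negative times.
\end{theorem}

\begin{remark}\label{unit}
{\rm A weak flow is cyclic by definition. It is also unit regular at interior times. Indeed, at
a point of density one a tangent flow is a plane of multiplicity one for $t<0$. Later it lies in
this plane and has multiplicity at most one. By (b), the rescaled cycles restricted to a unit
cylinder have degree $\pm1$ over the unit disc of the plane at $t=-1$. This degree is constant
for $|t|\le1$, because the cycles vary continuously and their supports stay near the plane. So
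the plane does not vanish, and (b) applies at $t=0$.}
\end{remark}

We can now follow an arbitrary weak continuation. For convenience we restart the time at zero.

\begin{proposition}\label{weak}
There are $\tau\in(0,1/3)$ and $\rho\in(0,1/4)$ with the following property for all small
$\ep$. Let $\mu_t$, $0\le t<3\tau$, be a cyclic unit regular integral Brakke flow in $\R^4$
whose initial measure is a measure $\mu$ from Proposition \ref{short}. Then
\begin{equation}\label{height}
|w|\le C\ep(1+r)
\end{equation}
on its support. Suppose also that for almost every $t$ there is a locally integral cycle $T_t$
with $\|T_t\|\le\mu_t$ and $\pi_\#T_t=2[\R^2]$. Then at some time $t\in(\tau,2\tau)$ every point
of the support with $r<3$ is regular, and the support contains a negative surface. Its boundary
is the whole intersection of the support with $\{r=R\}$, for some $R\in(1,2)$.
\end{proposition}
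{\it Proof:} In this proof $C$ is independent of $\tau$, $\rho$, $\ep$ and the flow. The symbol
$o(\cdot)$ refers to $\ep\to0$ with $\tau$ and $\rho$ fixed.

{\it Step 1. Height and excess.} The function $h=|w|^2-C\ep^2(1+r^2+4t)$ is initially
nonpositive on the support. It satisfies $\partial_th-\operatorname{tr}_PD^2h\le0$ for every
$2$-plane $P$. The monotonicity formula with the weight $h_+^3$ gives (\ref{height}).

Let $\mathcal J\in[0,1]$ be the absolute value of the Jacobian of $\pi$ on the tangent plane.
The hypothesis on $T_t$ gives, for almost every $t$,
$$E_t:=\pi_\#\mu_t-2\,dx\ \ge\ \pi_\#\big((1-\mathcal J)\mu_t\big)\ \ge\ 0 .$$
For $\chi=\exp(-\sqrt{1+r^2})$ we have
$|D^\perp\chi|^2\le\chi^2(1-\mathcal J^2)\le2\chi^2(1-\mathcal J)$. By (\ref{height}) and the
bound on area ratios, $\chi^2$ is admissible in Brakke's inequality. Hence
$$E_t(\chi^2)+\frac12\int_0^t\!\!\int\chi^2|H|^2d\mu_sds\le
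E_0(\chi^2)+4\int_0^tE_s(\chi^2)ds .$$
By (\ref{ubound}) and (\ref{initial}), $E_0(\chi^2)\le C\ep^2$. Gronwall's inequality yields,
for almost every $t$,
\begin{equation}\label{excess}
E_t(\{r\le3\})+\int_0^t\!\!\int_{r\le3}|H|^2d\mu_sds\le C\ep^2 .
\end{equation}

The square $u_*^2$ is single-valued on $\R^2$. Put $Z=w^2/\ep^2-u_*^2$ and $f=\eta(x)|Z|^2$, where
$\eta$ is a cut off function supported in $\{\frac12<r<3\}$ and equal to $1$ on $\{1\le r\le2\}$.
Then $\int f\,d\mu_0=o(1)$ by (\ref{initial}), and $|Df|\le C/\ep$ on the support of the flow.
Brakke's inequality and (\ref{excess}) give
\begin{equation}\label{close}
\int_{1\le r\le2}|Z|^2d\mu_t\le o(1)+\frac C\ep\int_0^t\!\!\int_{r\le3}|H|\,d\mu_sds
\le C\sqrt\tau .
\end{equation}

{\it Step 2. Regular times.} We choose $\tau$ and then $\rho$ so small that
$$Q(u;a,t)\le-1/50\qquad\text{for }|a|\le3,\ \tau\le t\le2\tau .$$
This is possible by Proposition \ref{gauss}. Indeed, the region $r\ge4$ contributes at most
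$Ce^{-c/\tau}$ to $|Q(u)-Q(u_*)|$, and by (\ref{ubound}) the contribution of $r\le\rho$ tends to
zero with $\rho$. One more smallness condition on $\tau$, independent of $\rho$, appears in Step 3.

Let $(a,\ep w_0)$, $|a|\le3$, be in the support at a time $t\in[\tau,2\tau]$. Then $|w_0|\le C$.
By monotonicity and (\ref{initial}), its Gaussian density satisfies
\begin{eqnarray*}
\Theta&\le&\int_\CC G_t(x-a)\,e^{-\ep^2|v-w_0|^2/4t}\Big(1+\frac{\ep^2}2|Dv|^2\Big)dx+\ep^3\\
&\le&2+\ep^2\int_\CC G_t(x-a)\Big(\frac{|Du|^2}2-\frac{|u-w_0|^2}{4t}\Big)dx+o(\ep^2)\\
&\le&2+\ep^2Q(u;a,t)+o(\ep^2)\ <\ 2 .
\end{eqnarray*}
In the last line the term linear in $w_0$ vanishes because $u$ is odd.

A cyclic stationary integral $2$-cone of density less than two is a plane of multiplicity one. To
see this, recall that its link is a geodesic network [AA]. The density bound allows at most three
edges at a point, counted with multiplicity, and three is excluded mod $2$. So the link is a union
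of great circles of total length less than $4\pi$.

By Theorem \ref{known}(c) and unit regularity, the singular points in the region above form a set
of parabolic dimension at most one. Its projection to the time axis has measure zero. We fix
$t\in(\tau,2\tau)$ outside this projection, such that $T_t$ exists and (\ref{excess}) holds. Then
$\Sigma=\operatorname{spt}\mu_t\cap\{r<3\}$ is a smooth properly embedded surface of multiplicity
one. In $\{r<3\}$ the cycle $T_t$ is a union of oriented components of $\Sigma$.

{\it Step 3. A good circle.} For almost every $R$ the slice $\Gamma_R=\Sigma\cap\{r=R\}$ is
transverse, and is a finite union of closed curves. Those belonging to $T_t$ have total degree two
over the circle. So $\int_{\Gamma_R}|\zeta'|\ge4\pi R$, where the prime denotes the derivative in
arc length. By (\ref{excess}), (\ref{close}), the coarea formula and Chebyshev's inequality, we can
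choose such an $R\in(1,2)$ with
\begin{equation}\label{slice}
\operatorname{length}\Gamma_R\le4\pi R+C\ep^2,\qquad\int_{\Gamma_R}|Z|^2\le C\sqrt\tau,
\end{equation}
\begin{equation}\label{thin}
\int_{t-\ep^2}^{t+\ep^2}E_s(\{|r-R|<\ep\})\,ds\le C\ep^5 .
\end{equation}
It follows that $\int_{\Gamma_R}|w'|^2\le2\int_{\Gamma_R}(1-|\zeta'|)\le C\ep^2$.

Let $\Gamma$ be a component of nonzero degree. Its length is at least $2\pi$, and along it $Z$ is
H\"older continuous with exponent $1/2$ and constant $C$. So (\ref{slice}) gives
$|Z|\le C\tau^{1/8}$ on $\Gamma$. We require $C\tau^{1/8}<1/100$. Since $|u_*|\ge1/2$ on the circle,
$w/\ep$ is everywhere on $\Gamma$ within $1/50$ of exactly one of the two values of $u_*$. This lifts
$\pi|_\Gamma$ to $\CC$, so the degree of $\Gamma$ is even. By the length bound it is $\pm2$, and all
other components have degree zero. Hence $\Gamma$ belongs to $T_t$ and has degree $+2$. Over each
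point of the circle it has two points at distance at least $\ep/2$ from each other.

{\it Step 4. The tangent planes along $\Gamma$.} We claim that for small $\ep$, over the disc of radius
$\ep/2$ about any point $a$ of the circle, $\Sigma$ consists of exactly two graphs of slope less than
$1/10$.

Otherwise take counterexamples with $\ep\to0$, and dilate parabolically by $1/\ep$ about $((a,0),t)$.
Over the unit disc $B$, for times $|s|<1$, the heights and the local masses are bounded by
(\ref{height}) and (\ref{excess}). By (\ref{thin}) the time integral of the rescaled excess is at most
$C\ep$. Pass to a limit flow $\bar\mu_s$. For almost every $s$ we have $\pi_\#\bar\mu_s=2\,dx$, and the
compactness theorem for integral currents gives a cycle $\bar T$ in $B\times\C$ with
$\|\bar T\|\le\bar\mu_s$ and $\pi_\#\bar T=2[B]$. Thus $\bar\mu_s=\|\bar T\|$, and $\bar T$ is calibrated
by $dx_1\wedge dx_2$. So it is a sum of two horizontal discs.

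The mean curvature of the limit vanishes, so $\bar\mu_s$ is nonincreasing in $s$. Its mass is constant,
hence it is static. The two points found in Step 3 converge to distinct points of its support over the
origin. The two discs are therefore distinct, and each has multiplicity one. By Theorem \ref{known}(b) the
convergence is smooth. This contradiction proves the claim.

Consequently $\Gamma_R=\Gamma$ is a curve $(Re^{i\theta},\gamma(\theta))$ with $|\gamma/\ep-u_*|<1/50$, and
both sheets along it are positively oriented. The winding number of $u_*$ on $\R/4\pi\mathbb Z$ is $-1$. So
the component of $\Sigma\cap\{r\le R\}$ which contains $\Gamma$ is negative. \hfill Q.E.D.

\medskip

From now on $\tau$ and $\rho$ are as in Proposition \ref{weak}, and $\ep$ is any fixed sufficiently small
number. We return to the compact K\"ahler-Einstein surface $M$.

Call a closed oriented surface $\Sigma_0\subset M$ {\it terminal} if there are $0<t_0<t_1$ with the following
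two properties. The mean curvature flow $\Sigma_t$ is a smooth family of immersions on $[0,t_0]$. Every weak
flow on $[t_0,t_1]$ starting from $\Sigma_{t_0}$ has, at each time of some open interval, a regular point which
is anti-holomorphic for the orientation given by $T_t$.

\begin{proposition}\label{plant}
Fix a chart centered at $X_0\in M$ in which $g(X_0)$ is Euclidean and $\omega(X_0)$ is $\omega_0$ or
$\sigma_0$. Let $\Sigma^i$ be closed oriented embedded surfaces and let $\lambda_i\to0$. Suppose that

(i) in the chart, $\lambda_i^{-1}\Sigma^i\to P_\ep$ smoothly on compact sets, as oriented surfaces of
multiplicity one;

(ii) in the metrics $\lambda_i^{-2}g$, every sequence of points of $\Sigma^i$ whose distance from $X_0$ tends to
infinity has a subsequence along which the pointed immersions converge smoothly to a plane or to a congruent copy
of $\gr(-\ep c_\infty z)$.

Then for large $i$ the surface $\Sigma^i$ is terminal, with $t_0=\lambda_i^2t_\ep$ and
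$t_1=\lambda_i^2(t_\ep+3\tau)$.
\end{proposition}
{\it Proof:} We work in the rescaled metrics. By (i) and (ii), $|A|\le K$ on $\Sigma^i$ for large $i$. Suppose
that along a subsequence $\max|A|$ first reaches $2K$ at a time $t_i'\le t_\ep$. The evolution inequality for
$|A|^2$ bounds $t_i'$ from below. A pointed limit at the maximum points is a complete flow in $\R^4$ on which
$|A|\le2K$, with equality somewhere. If it starts from $P_\ep$, this contradicts Proposition \ref{short}. Otherwise
it starts from a curve with $|A|\le K$ which is holomorphic for an orthogonal complex structure. Then (\ref{angle})
and the maximum principle show that it is static, again a contradiction. So the flows are smooth on $[0,t_\ep]$ with
$|A|\le2K$. They subconverge to a flow as in Proposition \ref{short}. Since the speeds are bounded, no other sheets
enter from far away.

Suppose that along a subsequence there are weak flows $(\mu_t^i,T_t^i)$ on $[t_\ep,t_\ep+3\tau]$ for which the
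conclusion fails. Join them to the smooth flows on $[0,t_\ep]$. By Theorem \ref{known}(a) and Remark \ref{unit}, they
subconverge to a cyclic unit regular flow $\mu_t$ in $\R^4$. It satisfies (\ref{height}) for $t\ge t_\ep$.

Given a disc $B$ in the $\zeta$-plane, there is therefore an $L$ such that, for large $i$ and $t\ge t_\ep$, the
supports avoid $\overline B\times\{L\le|w|\le L+1\}$. The restriction of $T_t^i$ to $B\times\{|w|<L\}$ has an integer
degree over $B$. This degree is continuous in $t$ and equals two at $t_\ep$, so it is always two. By the compactness
theorem for integral currents, the limit flow satisfies all the hypotheses of Proposition \ref{weak}.

Let $S$ be the negative surface given by that proposition. By Theorem \ref{known}(b) the convergence is smooth in a
space-time neighborhood of $S$. For large $i$ and all $t$ in an open interval, the regular part of $\mu_t^i$ thus
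contains a negative surface $S_t^i$. By the parity condition and the constancy theorem, $T_t^i$ has multiplicity
$\pm1$ on $S_t^i$. The sign is $+$, because the degree near the boundary circle is two. Proposition \ref{top} gives an
anti-holomorphic point on each $S_t^i$, which is a contradiction. \hfill Q.E.D.

\medskip

We are ready for the main result.

\begin{theorem}\label{main}
Let $M$ be a compact K\"ahler-Einstein surface, with scalar curvature of any sign.

(1) Every closed embedded symplectic surface $\Sigma\subset M$ is isotopic, through embedded symplectic surfaces, to a
terminal surface $\Sigma_0$. The isotopy can be supported in any given ball about a point of $\Sigma$.

(2) If $M=\C P^2$, then for every $\eta>0$ there is a terminal embedded symplectic sphere $\Sigma_0$ of degree two with
$\cos\alpha>1-\eta$.

(3) Every closed oriented embedded Lagrangian surface $\Sigma\subset M$ is Hamiltonian isotopic to a terminal one
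$\Sigma_0$. If $M$ is Calabi-Yau and $\Sigma$ is connected and almost calibrated, that is, its Lagrangian angle has
oscillation less than $\pi$, then $\Sigma_0$ can be chosen almost calibrated.

In each case all surfaces in a $C^\infty$-neighborhood of $\Sigma_0$ are terminal, and $t_1$ can be made arbitrarily
small. The flow of $\Sigma_0$ becomes singular at a time in $(t_0,t_1]$. No weak flow on $[t_0,t_1]$ which starts from the
smooth immersed surface $\Sigma_{t_0}$ satisfies $\cos\alpha\ge0$ almost everywhere for almost every time.
\end{theorem}
{\it Proof:} We first make $P_\ep$ flat at infinity. Write $y_1+iy_2=se^{i\vartheta}$. For large $s$ the surface $P_\ep$ is
the parabola $\zeta=\kappa w^2$, $\kappa=(\ep c_\infty)^{-2}$. This is the graph $x=D\Psi(y)$ of
$$\Psi=f(s)\cos3\vartheta,\qquad f=\kappa s^3/3 .$$
Any gradient graph over the $w$-plane is Lagrangian. It is symplectic when $\det D^2\Psi<1$. In that case its Lagrangian angle
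$\beta$, measured from that of the $w$-plane, satisfies
$$|\tan\beta|=\frac{|\Delta\Psi|}{1-\det D^2\Psi}.$$
If $f$ is a positive multiple of $s^n$ and $m=f/s^2$, then
\begin{eqnarray*}
\Delta\Psi&=&m(n^2-9)\cos3\vartheta,\\
-\det D^2\Psi&=&m^2\big(n(n-1)(9-n)\cos^23\vartheta+9(n-1)^2\sin^23\vartheta\big).
\end{eqnarray*}
For $3/2\le n\le3$ this gives $-\det D^2\Psi\ge2m^2$ and
$$|\tan\beta|\le\frac{|\Delta\Psi|}{2\sqrt{-\det D^2\Psi}}\le\frac{27/4}{2\sqrt{45/8}}<\frac32 .$$
Given a large $L$, change $f$ for $s\ge L$ so that $n=sf'/f$ decreases from $3$ to $3/2$, slowly as a function of $\log s$. This
changes the Hessian above by $O(m|sn'|)$, so we keep $-\det D^2\Psi\ge m^2$ and $|\tan\beta|<3/2$. Once $n=3/2$, the Hessian tends
to zero as $s\to\infty$. We cut $f$ off on a dyadic interval where the Hessian is very small.

The result is an embedded plane $N_L$ which is symplectic and Lagrangian, with $|\beta|<\arctan\frac32<\pi/3$. It agrees with $P_\ep$
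for $|w|\le L$, and with the $w$-plane outside a compact set. Before the cut off, both eigenvalues of $D^2\Psi$ have absolute value
comparable to $m$. Scaling therefore shows that $|\nabla^jA|\le C_js^{-j-1}$ for large $s$, uniformly in $L$.

There is a compactly supported isotopy from $N_L$ to the $w$-plane through embedded symplectic surfaces. To construct it, note that
$u_\delta/z$ is a nowhere vanishing function of $\zeta\in\C$. So $u_\delta=-c_\infty ze^h$, where $h$ is a compactly supported function
of $\zeta$ which is constant near $0$. The surfaces $\gr(-\ep c_\infty ze^{th})$, $0\le t\le1$, are embedded, and they are holomorphic
outside $\mathcal A$. By Proposition \ref{valley} their slope over $\mathcal A$ is at most $C\ep\delta^{-3}$, so they are symplectic. This
deforms $N_L$, within $|w|<L$, to the entire graph $x=D\Psi(y)$, where $\Psi$ has compact support and $\det D^2\Psi<1$. The graphs of
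$tD\Psi$ complete the isotopy.

There is also a compactly supported Hamiltonian isotopy of $(\R^4,\sigma_0)$ taking $N_L$ to the $w$-plane. By a theorem of Eliashberg and
Polterovich [EP], this holds for every embedded Lagrangian plane which is flat outside a compact set.

For (1), take $X_0\in\Sigma$. After a Hamiltonian isotopy supported near $X_0$, the tangent plane at $X_0$ is a positively oriented complex
line. Choose a chart at $X_0$ in which $\omega=\omega_0$, the metric is Euclidean at $X_0$, and $\Sigma$ is the oriented $w$-plane. For (3),
choose such a chart with $\omega=\sigma_0$. In both cases let $\Sigma^i$ be obtained by replacing the $w$-plane with $\lambda_iN_{L_i}$. Here
$L_i\to\infty$, and $\lambda_i\to0$ so fast that the supports of the scaled isotopies shrink to $X_0$. Then $\Sigma^i$ is isotopic to $\Sigma$
in the required way. The hypotheses of Proposition \ref{plant} hold, and all limits in (ii) are planes. So $\Sigma^i$ is terminal for large $i$.

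In the almost calibrated case, take $X_0$ where the Lagrangian angle of $\Sigma$ equals the midpoint of its range. On the inserted piece the angle
differs from this value by less than $\pi/3$ for large $i$. So $\Sigma^i$ is almost calibrated.

For (2), normalize the Fubini-Study metric to be Euclidean at the origin of an affine chart. Let $\Sigma^i$ be the closure of $\lambda_iP_\ep$ in
$\C P^2$. Outside a ball of radius $O(\lambda_i)$ it is the conic $\lambda_iZ_0Z_1=\kappa Z_2^2$, where $\zeta=Z_1/Z_0$ and $w=Z_2/Z_0$. The isometry
which exchanges $Z_0$ and $Z_1$ preserves this conic. On the half $|\zeta|\le1$, its dilation by $\lambda_i^{-1}$ is part of the fixed parabola
$\zeta=\kappa w^2$. Hence every limit in (ii) is a plane or this parabola, and Proposition \ref{plant} applies. The K\"ahler angle of $\Sigma^i$ is at
most $C\ep\delta^{-2}+o(1)$ as $i\to\infty$. So it suffices to choose $\ep$ small and then $i$ large.

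In all three cases there are $C^\infty$-neighborhoods $\mathcal U_i$ of $\Sigma^i$ such that every sequence chosen from them satisfies (i) and (ii).
Proposition \ref{plant} then shows that all members of $\mathcal U_i$ are terminal for large $i$. Also $t_1\to0$ as $i\to\infty$.

Finally, $\cos\alpha$ is negative near a regular anti-holomorphic point. This gives the last assertion of the theorem. A smooth flow of immersions is a weak
flow. It stays symplectic by (\ref{angle}), or Lagrangian by [Sm]. So it cannot exist on all of $[0,t_1]$. \hfill Q.E.D.

\vspace{.2in}
\begin{center}
{\large\bf REFERENCES}
\end{center}
\footnotesize
\begin{description}
\item[{[AA]}] W. K. Allard and F. J. Almgren, The structure of stationary one dimensional varifolds with positive density, Invent. Math. {\bf 34} (1976), 83-97.

\item[{[B]}] K. Brakke, The motion of a surface by its mean curvature, Princeton Univ. Press, 1978.

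\item[{[CL]}] J. Chen and J. Li, Mean curvature flow of surface in 4-manifolds, Adv. Math. {\bf 163} (2001), 287-309.

\item[{[CT]}] J. Chen and G. Tian, Moving symplectic curves in K\"ahler-Einstein surfaces, Acta Math. Sinica, English Series {\bf 16} (2000), 541-548.

\item[{[CW]}] A. A. Cooper and J. Wolfson, Lagrangian flows, Maslov index zero and special Lagrangians, arXiv:1606.02691.

\item[{[EH]}] K. Ecker and G. Huisken, Interior estimates for hypersurfaces moving by mean curvature, Invent. Math. {\bf 105} (1991), 547-569.

\item[{[EP]}] Y. Eliashberg and L. Polterovich, Local Lagrangian 2-knots are trivial, Ann. Math. {\bf 144} (1996), 61-76.

\item[{[EWW]}] T. Ekholm, B. White and D. Wienholtz, Embeddedness of minimal surfaces with total boundary curvature at most $4\pi$, Ann. Math. {\bf 155} (2002), 209-234.

\item[{[H]}] G. Huisken, Asymptotic behavior for singularities of the mean curvature flow, J. Diff. Geom. {\bf 31} (1990), 285-299.

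\item[{[HL1]}] X. Han and J. Li, The mean curvature flow approach to the symplectic isotopy problem, Int. Math. Res. Not. (2005), no. 26, 1611-1620.

\item[{[HL2]}] X. Han and J. Li, Singularities of symplectic and Lagrangian mean curvature flows, arXiv:math/0611857.

\item[{[HL3]}] X. Han and J. Li, Long time existence of the symplectic mean curvature flow, arXiv:1107.0829.

\item[{[I]}] T. Ilmanen, Elliptic regularization and partial regularity for motion by mean curvature, Mem. Amer. Math. Soc. {\bf 108} (1994), no. 520.

\item[{[J]}] D. Joyce, Conjectures on Bridgeland stability for Fukaya categories of Calabi-Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow, EMS Surv. Math. Sci. {\bf 2} (2015), 1-62.

\item[{[KT]}] K. Kasai and Y. Tonegawa, A general regularity theory for weak mean curvature flow, Calc. Var. PDE {\bf 50} (2014), 1-68.

\item[{[La]}] F. Laudenbach, A proof of Morse's theorem about the cancellation of critical points, C. R. Math. Acad. Sci. Paris {\bf 351} (2013), 483-488.

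\item[{[Li]}] Y. Li, Thomas-Yau conjecture and holomorphic curves, EMS Surv. Math. Sci. {\bf 12} (2025), 323-475.

\item[{[N]}] A. Neves, Finite time singularities for Lagrangian mean curvature flow, Ann. Math. {\bf 177} (2013), 1029-1076.

\item[{[Sh]}] V. Shevchishin, Pseudoholomorphic curves and the symplectic isotopy problem, arXiv:math/0010262.

\item[{[Sm]}] K. Smoczyk, A canonical way to deform a Lagrangian submanifold, arXiv:dg-ga/9605005.

\item[{[ST]}] B. Siebert and G. Tian, On the holomorphicity of genus two Lefschetz fibrations, Ann. Math. {\bf 161} (2005), 959-1020.

\item[{[SW]}] F. Schulze and B. White, A local regularity theorem for mean curvature flow with triple edges, J. Reine Angew. Math. {\bf 758} (2020), 281-305.

\item[{[Sz]}] G. Sz\'ekelyhidi, Generic neck pinch singularities along 2D Lagrangian mean curvature flow, arXiv:2602.15771.

\item[{[T]}] G. Tian, Symplectic isotopy in four dimension, First International Congress of Chinese Mathematicians (Beijing, 1998), AMS/IP Stud. Adv. Math. {\bf 20} (2001), 143-147.

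\item[{[To]}] Y. Tonegawa, A second derivative H\"older estimate for weak mean curvature flow, Adv. Calc. Var. {\bf 7} (2014), 91-138.

\item[{[W1]}] B. White, Stratification of minimal surfaces, mean curvature flows, and harmonic maps, J. Reine Angew. Math. {\bf 488} (1997), 1-35.

\item[{[W2]}] B. White, A local regularity theorem for mean curvature flow, Ann. Math. {\bf 161} (2005), 1487-1519.

\item[{[W3]}] B. White, Currents and flat chains associated to varifolds, with an application to mean curvature flow, Duke Math. J. {\bf 148} (2009), 41-62.

\item[{[Wa]}] M.-T. Wang, Mean curvature flow of surfaces in Einstein four-manifolds, J. Diff. Geom. {\bf 57} (2001), 301-338.

\item[{[We]}] S. Webster, Minimal surfaces in a K\"ahler surface, J. Diff. Geom. {\bf 20} (1984), 463-470.
\end{description}
\end{document}
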